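\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Blow-up rate and strict $L^2$-concentration for the\\ two-dimensional Zakharov system with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finite energy solutions of the planar Zakharov system that blow up at a finite time $T$, with no restriction on their mass. For every radial solution we prove a sharp self-similar bound on the time integral of the ion kinetic energy, and a polynomial bound on the energy norm. The mass carried by the lowest bound state of $-\Delta+n(t)$ has a limit. If this state accounts for the concentrating mass up to a small error, the blow-up rate is exactly $1/(T-t)$. This covers open sets of data of every mass above the ground state mass. A faster blow-up must approach a static state along a sequence of times. Without any symmetry, we prove that the concentrated mass is strictly larger than the ground state mass.
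\\\\
\textit{Keywords}: Zakharov system; blow-up rate; $L^2$-concentration; adiabatic invariant
\end{abstract}

\section{Introduction}

The subject of this paper is the Zakharov system in $\R^2$, written in Hamiltonian form:
\begin{equation}\label{Z}
\left\{\begin{array}{l}
iu_t+\Delta u=nu,\\
n_t=-\nabla\cdot v,\\
v_t=-\nabla(n+|u|^2),\\
(u,n,v)(0)=(u_0,n_0,v_0).
\end{array}\right.
\end{equation}
Here $u$ is complex, $n$ is real, and $v$ is a real curl-free vector field. Eliminating $v$ gives $n_{tt}-\Delta n=\Delta|u|^2$. In Zakharov's model of Langmuir collapse \cite{Z}, $u$ describes the electric field, $n$ the ion density and $v$ the ion velocity.

The Cauchy problem is locally well posed in the energy space $\mathcal X=H^1\times L^2\times L^2$ \cite{BC,GTV}, and also at lower regularity \cite{BHHT}. We consider solutions in $\mathcal X$, write $[0,T)$ for the maximal interval of existence, and denote the $L^2$ norm by $\|\cdot\|$. The mass $\|u\|^2$ and the energy
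\[
H=\|\nabla u\|^2+\int n|u|^2+\tfrac12\|n\|^2+\tfrac12\|v\|^2
\]
are conserved.

For infinite sound speed, \eqref{Z} becomes the mass-critical cubic Schr\"odinger equation (NLS). Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^3=0$, and put $M_Q=\|Q\|^2$. Glangetas and Merle \cite{GM2} proved that solutions of \eqref{Z} with mass at most $M_Q$ are global, and that a finite time blow-up concentrates at least the mass $M_Q$. Fang and Zhong \cite{FZ} extended the concentration theorem to radial data below the energy norm; see \cite{FPZ,Ki} for the global theory that followed.

Much less is known about the way in which solutions blow up. There are self-similar solutions whose energy norm is of order $(T-t)^{-1}$ \cite{GM1}, and Merle \cite{M2} showed that no blow-up is slower. Simulations suggest that this rate is the general one \cite{LPSSW}. Recently Ghoul, Liu and Masmoudi \cite{GLM} proved the stability of the self-similar solutions with mass close to $M_Q$. Liu \cite{L} proved that all radial solutions with negative energy blow up in finite time, settling a question from \cite{M1}. For data far from the special solutions, we know of no upper bound on the rate, sharp or not.

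We address two questions for large data: how fast a solution can blow up, and whether the value $M_Q$ in the concentration theorem can be attained. Define the \emph{concentrated mass}
\begin{equation}\label{mu}
\mu=\lim_{\epsilon\to0}\ \limsup_{t\to T}\ \sup_{x_1,x_2}\int_{B(x_1,\epsilon)\cup B(x_2,\epsilon)}|u(t)|^2 .
\end{equation}
For a radial solution this is the mass that concentrates at the origin, because a ball $B(x,\epsilon)$ with $|x|\ge\sqrt\epsilon$ carries mass $O(\sqrt\epsilon)$. Near a blow-up time, $-\Delta+n(t)$ has a negative lowest eigenvalue. Let $\phi(t)$ be the corresponding positive normalized eigenfunction, and let
\[
m(t)=\Big|\int u(t)\phi(t)\Big|^2
\]
be the mass in the lowest mode.

By a \emph{static state} we mean a radial $V\in L^2$ with $\inf\operatorname{spec}(-\Delta+V)=-1$ such that $V=-\sum_j|U_j|^2$, where the $U_j$ are mutually orthogonal radial eigenfunctions of $-\Delta+V$. The $U_j$ with eigenvalue above $-1$ are its \emph{excited modes}. The only static state without excited modes is $-Q^2$.

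\begin{thm}\label{th1}
Let $M>0$. There are $\gamma,\eta>0$, depending only on $M$, such that every radial solution with $\|u_0\|^2\le M$ and $T<\infty$ has the following properties. The constant $C_*$ depends on the solution, and $t$ is close to $T$.

{\rm(i)} The velocity blows up at the self-similar rate, in the sense that
\begin{equation}\label{vel}
0<\limsup_{t\to T}\ (T-t)\int_0^t\|v(s)\|^2\,ds<\infty .
\end{equation}
Moreover,
\begin{gather}
\int_0^t\int_{|x|\ge T-s}(|\nabla u|^2+n^2)\,dx\,ds\le\frac{C_*}{T-t},\label{ext}\\
\|\nabla u(t)\|+\|n(t)\|+\|v(t)\|\le C_*(T-t)^{-\gamma}.\label{poly}
\end{gather}

{\rm(ii)} There is $m_*\le\mu$ such that $|m(t)-m_*|\le C_*(T-t)$.

{\rm(iii)} If $\mu<m_*+\eta$, then
\begin{equation}\label{typeI}
\frac1{C_*(T-t)}\le\|\nabla u(t)\|+\|n(t)\|+\|v(t)\|\le\frac{C_*}{T-t}.
\end{equation}

{\rm(iv)} If \eqref{typeI} fails, there are $t_k\to T$ and $\lambda_k=o(T-t_k)$ such that $\lambda_k^2n(t_k,\lambda_k\cdot)$ converges weakly in $L^2$ to a static state $V$ whose lowest mode has mass $m_*$. Either the excited modes of $V$ have total mass at least $\eta$, or else $V=-Q^2$, $m_*=M_Q$ and $\mu\ge M_Q+\eta$.
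\end{thm}

Thus a radial collapse that traps a single mode has the self-similar rate, however large its mass is. The hypothesis of (iii) can be checked on the initial data.

\begin{cor}\label{cor}
For every $M>M_Q$ there is $\eta_1>0$ with the following property. If radial data satisfy
\[
\|u_0\|^2<M,\qquad H<-1/\eta_1,\qquad \|u_0\|^2-m(0)<\eta_1,
\]
then $T<\infty$ and \eqref{typeI} holds.
\end{cor}

These conditions are open and do not require closeness to any particular profile. For example, take any radial $n_0$ with a bound state, and any radial $v_0$. Let $u_0$ be a multiple of $\phi(0)$, large enough to make $H<0$, and rescale the data to a small length. With $n_0=-Q^2$ and $v_0=0$, every mass above $M_Q$ is obtained.

Our second theorem needs no symmetry.

\begin{thm}\label{th2}
Every solution with $T<\infty$ satisfies $\mu>M_Q$.

More precisely, for each $M$ there is $\eta_0>0$ such that, if $\|u_0\|^2\le M$ and $\mu<M_Q+\eta_0$, then $m(t)$ converges to a number $m_*>M_Q$. In that case there are points $x(t)$ such that
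\[
\liminf_{t\to T}\int_{B(x(t),\epsilon)}|u(t)|^2\ge m_*\qquad\text{for every }\epsilon>0 .
\]
\end{thm}

This separates \eqref{Z} from NLS, whose stable blow-up concentrates exactly $M_Q$ \cite{MR}. The masses of the solutions in \cite{GM1} come arbitrarily close to $M_Q$, so there is no uniform gap.

\begin{rem}
We do not prove \eqref{typeI} for all radial solutions. The two scenarios in {\rm(iv)} remain open, and for them we only have {\rm(i)} and {\rm(ii)}. Radial symmetry is essential to our upper bounds. Unlike \cite{FZ}, we assume finite energy throughout.
\end{rem}

The proofs rest on three observations.

First, the lowest eigenvalue of $-\Delta+n$ is comparable to the square of the energy norm, and its logarithmic derivative is bounded by $\|v\|$. So it is enough to control the velocity.

Second, Liu's argument with a shrinking radius \cite{L}, which is based on Merle's virial identity \cite{M1}, can be applied in both time directions and at every scale. This gives an a priori bound on the velocity for any sign of the energy. The idea of deriving rates from a blow-up criterion or a localized virial identity appears, for other equations, in \cite{MZ,MRS}.

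Third, at length $\lambda$ the potential moves on the time scale $\lambda$, while $u$ oscillates on the time scale $\lambda^2$. So $m(t)$ is an adiabatic invariant, and we correct it as in the quantum adiabatic theorem \cite{Ka}. The instantaneous ground state of $-\Delta+n$ is also used in \cite{GLM}, near the self-similar solutions. Here the corrected quantity is controlled for large solutions. Near $Q$, its error is bounded by a multiple of the excess $m-M_Q$ plus $\lambda^2$, and this prevents the excess from vanishing in finite time.

Section 2 collects notation and spectral estimates, and Section 3 introduces the blow-up scale. The virial and the modified mass are estimated in Sections 4 and 5. Theorem \ref{th2} is proved in Section 6, and Theorem \ref{th1} and its corollary in Section 7.

\section{Notations, Norms and Estimates}

We fix $M$ and consider solutions of mass at most $M$. Unless stated otherwise, $C$ depends only on $M$. We write $\langle f,g\rangle=\int f\bar g$, $\langle y\rangle=(1+|y|^2)^{1/2}$, $H_\pm=\max(\pm H,0)$, and
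\[
E(f)=\|\nabla f\|^2-\tfrac12\|f\|_{L^4}^4,\qquad\text{so that}\quad H=E(u)+\tfrac12\|n+|u|^2\|^2+\tfrac12\|v\|^2 .
\]
The following facts are standard.

1. The sharp Gagliardo--Nirenberg inequality \cite{W,Kw} reads
\begin{equation}\label{GN}
\tfrac12\|f\|_{L^4}^4\le M_Q^{-1}\|f\|^2\|\nabla f\|^2 .
\end{equation}
Equality holds only for multiples of translates and dilates of $Q$. The function $Q$ is the unique positive radial $H^1$ solution of its equation. It is decreasing, decays exponentially, and satisfies $\int Q^4=2M_Q$.

2. Summing the Gagliardo--Nirenberg inequality over squares of side $R$ gives
\begin{equation}\label{locGN}
\|f\|_{L^4}^4\le C\sup_x\|f\|_{L^2(B(x,R))}^2\,\big(\|\nabla f\|^2+R^{-2}\|f\|^2\big).
\end{equation}

3. (Hmidi--Keraani \cite[Theorem 1.1]{HK}.) Let $f_k$ be bounded in $H^1$, with $\liminf\|\nabla f_k\|>0$ and $\limsup E(f_k)\le0$. Then a subsequence of translates of $f_k$ converges weakly to some $U$ with $\|U\|^2\ge M_Q$.

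4. The embedding $H^1_{\rm rad}\subset L^4$ is compact. Multiplication is bounded from $H^2\times H^s$ to $H^s$ for $|s|\le2$, and hence from $H^1\times H^{-1}$ to $H^{-2}$.

\medskip
For real $V\in L^2$, the operator $L_V=-\Delta+V$ is self-adjoint on $H^2$ and has essential spectrum $[0,\infty)$. Put $\omega(V)=-\inf\operatorname{spec}L_V$. If $\omega=\omega(V)>0$, then $-\omega$ is a simple eigenvalue, with a positive normalized eigenfunction $\phi$ that is radial when $V$ is. Let $\Pi$ be the orthogonal projection onto $\phi^\perp$, and let $G=(L_V+\omega)^{-1}\Pi$. The objects $\omega,\phi,G$ depend smoothly on $V\in L^2$. Expanding the square gives
\begin{equation}\label{Keller}
\tfrac12\|V\|^2-M_Q\,\omega=\tfrac12\|V+M_Q\phi^2\|^2+E\big(\sqrt{M_Q}\,\phi\big).
\end{equation}
By \eqref{GN}, the last term is nonnegative, so $2M_Q\omega\le\|V\|^2$. This is Keller's inequality \cite{Ke}.

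When $\omega(V)=1$, we say that $V$ has \emph{gap} $g\in(0,1]$ if $L_V\ge-1+g$ on $\phi^\perp$. For radial $V$ we may restrict this condition, and all operators, to radial functions. We then speak of the \emph{radial class}.

\begin{lem}\label{CT}
Let $\|V\|\le K$ and $\omega(V)=1$, and let $V$ have gap $g$. There are $\alpha_0,B>0$, depending only on $K$ and $g$, such that for $h=\alpha\langle y\rangle$ with $0\le\alpha\le\alpha_0$,
\[
\|e^h\phi\|_{H^2}\|e^{-h}\phi\|\le B,\qquad \|e^hGe^{-h}\|_{H^s\to H^{s+2}}\le B\quad(s=-2,-1,0).
\]
The same holds in the radial class.
\end{lem}

\begin{proof}
We use the Combes--Thomas argument \cite{CT}. Since $\|Vf\|\le\frac12\|\Delta f\|+C_K\|f\|$, the resolvent $(L_V-z)^{-1}$ is uniformly bounded from $L^2$ to $H^2$ on the circle $|z+1|=g/2$. Conjugation by $e^{\pm h}$ changes $L_V$ by a first order operator with coefficients $O(\alpha)$. For small $\alpha$, a Neumann series gives the same bound for the conjugated resolvent. (Apply this first to bounded approximations of $h$.)

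Both $1-\Pi$ and $G$ are Cauchy integrals of the resolvent over this circle. This proves the first bound and the case $s=0$. The other cases follow by duality and interpolation.
\end{proof}

\begin{lem}\label{radgap}
Let $V_k$ be radial, with $\|V_k\|\le K$, $\omega(V_k)\to1$ and $V_k\rightharpoonup V$. Then $\omega(V)=1$, and the ground states converge in $H^1$.

Moreover, there is $g=g(K)>0$ such that every radial $V$ with $\|V\|\le K$ and $\omega(V)=1$ has gap $g$ in the radial class.
\end{lem}

\begin{proof}
Passing to the limit in the quadratic forms gives $\omega(V)\le1$. Let $f_k$ be normalized radial eigenfunctions of $L_{V_k}$ whose eigenvalues tend to $-1$. They are bounded in $H^1$, so a subsequence converges weakly in $H^1$ and strongly in $L^4$ to some $f$ with $L_Vf=-f$. Furthermore,
\[
\|f_k\|_{H^1}^2=-\int V_k|f_k|^2+o(1)\longrightarrow-\int V|f|^2=\|f\|_{H^1}^2 .
\]
So the convergence is strong in $H^1$, which proves the first claim.

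If there were no uniform gap, we could apply this to two orthogonal sequences of eigenfunctions. The lowest eigenvalue of the limit operator would then be multiple, which is impossible.
\end{proof}

The next lemma shows that $-\Delta-Q^2$ has only one bound state. Its proof is an estimate of Bargmann type \cite{Ba}.

\begin{lem}\label{Barg}
There is $\kappa_0<1$ such that every $f\in H^1$ with mean zero on the unit circle satisfies
\[
\int Q^2|f|^2\le\kappa_0\|\nabla f\|^2,\qquad \|e^{-\alpha\langle y\rangle}f\|\le C_\alpha\|\nabla f\|\quad(\alpha>0).
\]
\end{lem}

\begin{proof}
Expand $f=\sum f_\ell(r)e^{i\ell\vartheta}$. For $\ell\ne0$,
\[
|f_\ell(r)|^2\le\int_0^\infty|f_\ell||f_\ell'|\,ds\le\tfrac12\int_0^\infty\big(|f_\ell'|^2+\ell^2s^{-2}|f_\ell|^2\big)s\,ds .
\]
Since $f_0(1)=0$, we also have $|f_0(r)|^2\le|\log r|\int_J|f_0'|^2s\,ds$, where $J$ is the interval between $1$ and $r$. Hence, for a radial weight $W\ge0$, the integral $\int W|f|^2$ is at most $\|\nabla f\|^2$ times the largest of the three numbers
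\[
\tfrac12\int_0^\infty Wr\,dr,\qquad\int_0^1W|\log r|\,r\,dr,\qquad\int_1^\infty W(\log r)\,r\,dr .
\]
This proves the second inequality. It remains to check that all three numbers are less than $1$ when $W=Q^2$.

Put $\beta=\int_0^\infty Q^2r\,dr=M_Q/2\pi$. A Gaussian is not an optimizer in \eqref{GN}, and testing with it gives $M_Q<4\pi$. So the first number is $\beta/2<1$. By Cauchy--Schwarz, the second is at most $(2\beta)^{1/2}(1/4)^{1/2}<1$.

For the third, multiply $Q''+Q'/r-Q+Q^3=0$ by $r^3Q$ and by $r^4Q'$, and integrate in $dr$. This gives
\[
\int r^3(Q'^2+Q^2-Q^4)\,dr=2\beta,\qquad \int r^3(Q'^2-2Q^2+Q^4)\,dr=0 .
\]
Since $Q$ is decreasing, $r^2Q^2\le2\int_0^rQ^2s\,ds$, and so $\int r^3Q^4dr\le\beta^2$. Therefore $3\int r^3Q^2dr\le2\beta+2\beta^2<12$. As $\log r\le r^2/(2e)$, the third number is less than $2/e$.
\end{proof}

\begin{lem}\label{coer}
There are absolute constants $\alpha,\kappa,c,B>0$ with the following property. Let $h=\alpha\langle y\rangle$, $\omega(V)=1$ and $\|V+Q^2\|\le\kappa$. Then
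\begin{equation}\label{wts}
\|e^h\phi\|_{H^2}\le B,\qquad\|e^hGe^{-h}\|_{H^s\to H^{s+2}}\le B\quad(s=-2,-1,0).
\end{equation}
If moreover $|\nu-M_Q|\le\kappa$, then every $w\in H^1$ orthogonal to $\phi$ satisfies
\begin{equation}\label{coerc}
\langle L_Vw,w\rangle\ge c\big(\|\nabla w\|^2+\|e^{-h}w\|^2\big)-2\int|V+\nu\phi^2|\,|w|^2 .
\end{equation}
\end{lem}

\begin{proof}
Here $o(1)$ refers to $\kappa\to0$. By Lemma \ref{Barg}, the only negative spectrum of $-\Delta-Q^2$ is the simple eigenvalue $-1$. So $V$ has gap $1/2$ for small $\kappa$, and $\|\sqrt\nu\,\phi-Q\|_{H^2}=o(1)$. Choose $\alpha$ so small that Lemma \ref{CT} applies to $2h$. This gives \eqref{wts}, and also
\[
|\nu\phi^2-Q^2|\le o(1)\,e^{-2h}.
\]

Write $w=f+\zeta\phi$, where $\zeta\in\mathbb C$ is chosen so that $f$ has mean zero on the unit circle. Since $w\perp\phi$, we have $\langle L_Vw,w\rangle=\langle L_Vf,f\rangle+|\zeta|^2$. Put $\xi=V+\nu\phi^2$, so that $\|\xi\|=o(1)$. Lemma \ref{Barg} and the bound $|f|^2\le2|w|^2+2|\zeta|^2\phi^2$ give
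\[
\langle L_Vf,f\rangle\ge(1-\kappa_0-o(1))\|\nabla f\|^2-2\int|\xi||w|^2-o(1)|\zeta|^2 .
\]
Finally, $\|\nabla w\|^2+\|e^{-h}w\|^2\le C(\|\nabla f\|^2+|\zeta|^2)$ with an absolute constant.
\end{proof}

\section{Local Existence Theory and the Blow-up Scale}

We use the following consequences of the local theory \cite{BC,GTV}. Data in $\mathcal X$ give a unique maximal solution in $C([0,T);\mathcal X)$, within the class of those papers. It depends continuously on the data on compact time intervals, and it keeps any higher regularity and any radial symmetry. If $T<\infty$, its $\mathcal X$ norm tends to infinity as $t\to T$.

Each differential identity below is derived for smooth solutions. The functional being differentiated and its derivative are both continuous functions of $(u,n,v)\in\mathcal X$, on the open set $\omega(n)>0$ when $\phi$ is involved. So the identity extends to all solutions by approximation.

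Put $\omega(t)=\omega(n(t))$. When $\omega>0$, let $\lambda=\omega^{-1/2}$. Given a center $x_0$, which is $0$ for radial solutions, define
\[
(\tilde u,\tilde n,\tilde v)(y)=(\lambda u,\lambda^2n,\lambda^2v)(x_0+\lambda y).
\]
Then $\omega(\tilde n)=1$ and $\|\tilde v\|=\lambda\|v\|$. The rescaled triple has the same mass as before, and its energy is $\lambda^2H$.

\begin{prop}\label{scale}
Every $(u,n,v)\in\mathcal X$ of mass at most $M$ satisfies
\begin{equation}\label{equiv}
2M_Q\omega\le\|n\|^2\le4H+C\|\nabla u\|^2,\qquad\|\nabla u\|^2+\|n\|^2+\|v\|^2\le C(\omega+H_+).
\end{equation}
At times when $\omega>0$ and $H\le\omega$, a solution satisfies $\|\tilde u\|_{H^1}+\|\tilde n\|+\|\tilde v\|\le K$ for some $K=K(M)$, and
\begin{equation}\label{omegadot}
|\dot\omega|\le C\omega\|v\|,\qquad|\dot\lambda|\le C\|\tilde v\|\le C .
\end{equation}
\end{prop}

\begin{proof}
The first inequality follows from \eqref{Keller}, and the second from $H\ge\frac14\|n\|^2-\|u\|_{L^4}^4$. Since $\langle L_nu,u\rangle\ge-M\omega$, we have
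\begin{equation}\label{Mom}
\|n\|^2+\|v\|^2\le2H+2M\omega .
\end{equation}
Also $\|\nabla u\|^2\le H+C\|n\|\|\nabla u\|$ by \eqref{GN}. This proves \eqref{equiv} and the bound by $K$.

First order perturbation theory gives $\dot\omega=-\int n_t\phi^2=-\int v\cdot\nabla(\phi^2)$. The ground state of $\tilde n$ is bounded in $H^2$, so $\|\nabla(\phi^2)\|\le C\omega$. This proves \eqref{omegadot}.
\end{proof}

In particular, if $T<\infty$, then $\omega\to\infty$, and for $t$ near $T$,
\begin{equation}\label{lower}
\|\nabla u\|\sim\|n\|\sim\lambda^{-1},\qquad\|v\|\le C\lambda^{-1},\qquad\lambda(t)\le C(T-t).
\end{equation}
The last inequality recovers the lower bound of \cite{M2}.

\section{Estimates for the Localized Virial}

In this section the solution is radial. For $R>0$ and $r=|x|$, put
\[
\theta_R=\frac{r^2}{R^2+r^2},\qquad X_R=\frac{x}{\sqrt{1+r^2/R^2}},
\]
\[
Y_R=-\int X_R\cdot\big(\im(\bar u\nabla u)+nv\big),\qquad D_R=\|v\|^2+\int\theta_R(|\nabla u|^2+n^2).
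\]
The next lemma and its choice of multiplier are due to Liu \cite{L}. We include the proof, since we need it for either sign of the energy.

\begin{lem}\label{virial}
For every $R>0$,
\[
\partial_tY_R\ge\tfrac14D_R-2H-CR^{-2},\qquad\max\big(|Y_R|/R,\ |\partial_RY_R|\big)\le\tfrac12(D_R+M).
\]
\end{lem}

\begin{proof}
For a smooth vector field $X$ that is bounded together with its derivatives, conservation of momentum reads \cite{M1}
\begin{align*}
\frac d{dt}\int X\cdot\big(\im(\bar u\nabla u)+nv\big)
={}&\int\sum_{j,k}\partial_kX_j\big(2\re(\partial_j\bar u\,\partial_ku)+v_jv_k\big)\\
&+\int(\nabla\cdot X)\big(n|u|^2+\tfrac12n^2-\tfrac12|v|^2\big)-\tfrac12\int|u|^2\Delta(\nabla\cdot X).
\end{align*}
Let $\sigma=\sqrt{1-\theta_R}$. The Jacobian of $X_R$ has radial eigenvalue $\sigma^3$ and angular eigenvalue $\sigma$. Therefore
\begin{align*}
\partial_tY_R+2H={}&\int2(1-\sigma^3)|\nabla u|^2+\int(2-\sigma-\sigma^3)\big(n|u|^2+\tfrac12n^2\big)\\
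&+\int\Big(1+\frac{\sigma-\sigma^3}2\Big)|v|^2+O(MR^{-2}).
\end{align*}
We have $1-\sigma^3\ge\theta_R$ and $\theta_R\le2-\sigma-\sigma^3\le\frac52\theta_R$. Also $n|u|^2+\frac12n^2\ge\frac14n^2-|u|^4$.

Since $\theta_R$ is increasing and $\sqrt{\theta_R}\le r/R$,
\[
\theta_R(r)|u(r)|^2\le2\int_r^\infty\theta_R|u||u_r|\,ds\le\frac{\sqrt M}{\pi R}\|\sqrt{\theta_R}\,\nabla u\| .
\]
Thus $\frac52\int\theta_R|u|^4\le\int\theta_R|\nabla u|^2+CR^{-2}$, which gives the first inequality. The second follows from $|X_R|=R\sqrt{\theta_R}$, $|\partial_RX_R|=\theta_R^{3/2}$ and Cauchy--Schwarz.
\end{proof}

\begin{prop}\label{univ}
If $R\le1$ and $[t-R,t+2R]\subset[0,T)$, then
\begin{equation}\label{U}
\int_t^{t+R}D_R(s)\,ds+H_-R\le C\big(R^{-1}+H_+R\big).
\end{equation}
\end{prop}

\begin{proof}
Put $R_0=R/8$ and $t_1=t+R$. For $t_1\le s<t_1+R$, let $\varrho(s)=R_0-(s-t_1)/8$. By Lemma \ref{virial},
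\[
\frac d{ds}Y_{\varrho(s)}(s)\ge\frac3{16}D_\varrho-C(\varrho^{-2}+H_+)\ge\frac3{8\varrho}Y_\varrho-C(\varrho^{-2}+H_+).
\]
Hence $\frac d{ds}(\varrho^3Y_\varrho)\ge-C(\varrho+H_+\varrho^3)$. The solution is bounded in $\mathcal X$ on $[t_1,t_1+R]$, so $\varrho^3Y_\varrho\to0$ as $s\to t_1+R$. Integrating, we obtain
\[
Y_{R_0}(t+R)\le C(R^{-1}+H_+R).
\]
The time reversal $(u,n,v)(s)\mapsto(\bar u,n,-v)(-s)$ preserves \eqref{Z} and changes the sign of $Y$. The same argument on $[t-R,t]$ therefore gives
\[
Y_{R_0}(t)\ge-C(R^{-1}+H_+R).
\]
Now integrate the first inequality of Lemma \ref{virial} over $[t,t+R]$ at the fixed radius $R_0$, and use $D_R\le D_{R_0}$.
\end{proof}

\section{Estimates for the Modified Mass}

In this section no symmetry is assumed. On a time interval where $\omega>0$, put
\[
a=\int u\phi,\qquad w=u-a\phi,\qquad m=|a|^2 .
\]
The time derivative of $m$ can be as large as $\lambda^{-1}$, which is not integrable up to $T$. We remove its main part by setting
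\[
\psi=G\dot\phi,\qquad b=\int u\psi=\int w\psi,\qquad m^\sharp=m+2\im(\bar ab).
\]
The functions $\phi$ and $w$ are rescaled in the same way as $u$.

\begin{prop}\label{adiab}
The function $m^\sharp$ is $C^1$ in time. Suppose that at some time $H\le\omega$, and that the potential $\tilde n$ satisfies \eqref{wts} with a weight $h=\alpha\langle y\rangle$, $\alpha\ge0$. For a radial solution, it is enough that \eqref{wts} hold in the radial class. Then at that time
\begin{align}
|m^\sharp-m|&\le C\lambda\|\tilde v\|\,\|e^{-h}\tilde w\|,\label{ad1}\\
|\dot m^\sharp|&\le C\big(\|\tilde n+|\tilde u|^2\|+\|\tilde v\|\big)\|e^{-h}\tilde w\|,\label{ad2}
\end{align}
where $C$ depends only on $M$ and $B$.
\end{prop}

\begin{proof}
The functions $\phi$ and $\psi$ are real, $\dot\phi\perp\phi$, and $(L_n+\omega)\psi=\dot\phi$. Put $p=\int u\dot\phi=\int w\dot\phi$. From $u_t=-iL_nu$ we get
\[
\dot a=i\omega a+p,\qquad\dot b=i\omega b-ip+\int u\dot\psi .
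\]
So $\dot m=2\re(\bar ap)$, and $\frac d{dt}(\bar ab)=\bar pb-i\bar ap+\bar a\int u\dot\psi$. The terms containing $\bar ap$ cancel in $\dot m^\sharp$. The part $a\phi$ of $u$ contributes a real number to $\bar a\int u\dot\psi$. Hence
\begin{equation}\label{mdot}
\dot m^\sharp=2\im(\bar pb)+2\im\Big(\bar a\int w\,\Pi\dot\psi\Big).
\end{equation}
Differentiating $(L_n+\omega)\phi=0$ and $(L_n+\omega)\psi=\dot\phi$ gives
\begin{equation}\label{ders}
\begin{gathered}
\dot\phi=-G(\dot n\phi),\qquad\Pi\ddot\phi=-G\big(\ddot n\phi+2(\dot n+\dot\omega)\dot\phi\big),\\
\Pi\dot\psi=G\big(\Pi\ddot\phi-(\dot n+\dot\omega)\psi\big).
\end{gathered}
\end{equation}
Here $\dot n=-\nabla\cdot v\in H^{-1}$ and $\ddot n=\Delta(n+|u|^2)\in H^{-2}$. By the product rules of Section 2, $m^\sharp$ and the right side of \eqref{mdot} are continuous functions of $(u,n,v)\in\mathcal X$. So \eqref{mdot} holds for all solutions.

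Now rescale space by $\lambda$, frozen at the given time, and let a prime denote $\lambda\partial_t$. Write $\tilde G$ and $\tilde\omega$ for the rescaled $G$ and $\omega$. Then $\tilde n'=-\nabla\cdot\tilde v$ and $\tilde n''=\Delta(\tilde n+|\tilde u|^2)$. The functions $\dot\phi$, $\psi$ and $\dot\psi$ become $\lambda^{-1}\tilde\phi'$, $\lambda\tilde G\tilde\phi'$ and $(\tilde G\tilde\phi')'$, respectively. We have $\|\tilde n'\|_{H^{-1}}+|\tilde\omega'|\le C\|\tilde v\|$. Using \eqref{wts} and the product rules in \eqref{ders}, we obtain successively
\begin{align*}
\|e^h\tilde\phi'\|_{H^1}+\|e^h\tilde G\tilde\phi'\|_{H^2}&\le C\|\tilde v\|,\\
\|e^h\Pi\tilde\phi''\|+\|e^h\Pi(\tilde G\tilde\phi')'\|&\le C\big(\|\tilde n+|\tilde u|^2\|+\|\tilde v\|^2\big).
\end{align*}
In particular, $|b|\le C\lambda\|\tilde v\|\|e^{-h}\tilde w\|$ and $|p|\le C\lambda^{-1}\|\tilde v\|\|e^{-h}\tilde w\|$. Since $|a|$, $\|\tilde v\|$ and $\|\tilde w\|$ are bounded, \eqref{ad1} and \eqref{ad2} follow.
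\end{proof}

\section{Proof of Theorem \ref{th2}}

We first show that a nearly minimal concentration takes place close to $Q$.

\begin{lem}\label{nearQ}
For every $\kappa_1>0$ there is $\eta_0=\eta_0(M,\kappa_1)\in(0,1)$ with the following property. Let $(u,n,v)\in\mathcal X$ have mass at most $M$, energy at most $\eta_0$, and $\omega(n)=1$. Suppose that, for some $R\ge1/\eta_0$, every union of two balls of radius $R$ carries mass at most $M_Q+\eta_0$. Then, after a translation,
\[
\|n+Q^2\|\le\kappa_1,\qquad\sup_x\|w\|^2_{L^2(B(x,R))}\le\kappa_1 .
\]
\end{lem}

\begin{proof}
Consider a sequence of such triples with $\eta_0\to0$ and radii $R_k\to\infty$. By \eqref{equiv}, it is bounded in $\mathcal X$, and $\|\nabla u_k\|$ is bounded below. Also $\limsup E(u_k)\le0$. By the Hmidi--Keraani theorem, we may assume that $u_k\rightharpoonup U$ in $H^1$ with $\|U\|^2\ge M_Q$. Put $r_k=u_k-U$.

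If $\Omega_k$ is the union of $B(0,R_k)$ and any ball of radius $R_k$, then
\[
M_Q+o(1)\ge\int_{\Omega_k}|u_k|^2=\|U\|^2+\int_{\Omega_k}|r_k|^2+o(1).
\]
Hence $\|U\|^2=M_Q$ and $\sup_x\|r_k\|_{L^2(B(x,R_k))}\to0$. By \eqref{locGN}, $r_k\to0$ in $L^4$. Consequently
\[
o(1)\ge E(u_k)+\tfrac12\|n_k+|u_k|^2\|^2\ge E(U)+\tfrac12\|n_k+|u_k|^2\|^2+o(1).
\]
Since $E(U)\ge0$, we get $E(U)=0$ and $n_k\to-|U|^2$ in $L^2$. So $U$ equals $Q$ up to phase, translation and $L^2$ scaling. The condition $\omega=1$ fixes the scale. After a translation, $n_k\to-Q^2$ and $a_k\phi_k\to U$ in $L^2$. Thus $\|w_k-r_k\|\to0$, and both conclusions hold for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $h,\kappa,c$ be as in Lemma \ref{coer}. Let $\kappa_1\le\kappa$ be a small absolute constant, to be fixed below, and take $\eta_0$ from Lemma \ref{nearQ}. If $\mu\ge M_Q+\eta_0$, there is nothing to prove. Otherwise there is $\epsilon>0$ such that, for $t$ near $T$, any two balls of radius $\epsilon$ together carry mass at most $M_Q+\eta_0$.

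Since $\lambda\to0$, Lemma \ref{nearQ} applies to the rescaled solution with $R=\epsilon/\lambda$, for all $t$ near $T$. It provides a center $x_0=x(t)$. This center is used only in estimates at a fixed time, so we need no regularity of $x(t)$.

\medskip\noindent
{\bf Step 1. The excess mass controls the deviation from $Q$.}
Put $\delta=m-M_Q$ and $\xi=\tilde n+M_Q\tilde\phi^2$. The decomposition $\tilde u=a\tilde\phi+\tilde w$ gives
\[
\lambda^2H=\tfrac12\|\tilde v\|^2+\tfrac12\|\tilde n\|^2-m+\langle L_{\tilde n}\tilde w,\tilde w\rangle .
\]
By \eqref{Keller}, and by \eqref{coerc} with $\nu=M_Q$,
\[
\delta+\lambda^2H\ge\tfrac12\|\tilde v\|^2+\tfrac14\|\xi\|^2+c\big(\|\nabla\tilde w\|^2+\|e^{-h}\tilde w\|^2\big)-4\|\tilde w\|_{L^4}^4 .
\]
By \eqref{locGN}, $\|\tilde w\|_{L^4}^4\le C_0\kappa_1(\|\nabla\tilde w\|^2+M\lambda^2\epsilon^{-2})$ with an absolute constant $C_0$. Fix $\kappa_1$ so that $4C_0\kappa_1\le c/2$. Then there is $A\ge1$, depending on the solution, such that
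\begin{equation}\label{dev}
\|\tilde v\|^2+\|\xi\|^2+\|\nabla\tilde w\|^2+\|e^{-h}\tilde w\|^2\le C(\delta+A\lambda^2).
\end{equation}
Set $z=\delta+2A\lambda^2$. By \eqref{dev}, $\delta+A\lambda^2\ge0$. Hence $z\ge A\lambda^2>0$ and $z\ge|\delta|$.

\medskip\noindent
{\bf Step 2. The excess cannot vanish in finite time.}
We have
\[
\tilde n+|\tilde u|^2=\xi+\delta\tilde\phi^2+2\tilde\phi\,\re(\bar a\tilde w)+|\tilde w|^2 .
\]
Here $|\tilde\phi|\le Ce^{-h}$, $\|\tilde w\|_{L^4}^2\le C\|\nabla\tilde w\|$, and $\delta$ is bounded. So \eqref{dev} gives $\|\tilde n+|\tilde u|^2\|\le C\sqrt z$. Proposition \ref{adiab} and \eqref{omegadot} now yield
\[
|m^\sharp-m|\le C\lambda z,\qquad|\dot m^\sharp|\le Cz,\qquad\Big|\frac d{dt}\lambda^2\Big|\le C\lambda\sqrt z\le Cz .
\]
Let $Z=m^\sharp-M_Q+2A\lambda^2$. Then $Z=(1+O(\lambda))z$, so $Z>0$ and $|\dot Z|\le CAZ$ near $T$. Thus $\log Z$ is Lipschitz, and $Z$ has a positive limit as $t\to T$. Since $\lambda\to0$, it follows that $m(t)\to m_*>M_Q$.

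Finally, $\phi(t)$ decays exponentially at the scale $\lambda$ around $x(t)$. For any $\epsilon'>0$, we therefore have $|a(t)|\le\|u(t)\|_{L^2(B(x(t),\epsilon'))}+o(1)$. This proves the last assertion, and shows that $\mu\ge m_*>M_Q$.
\end{proof}

\section{Proof of Theorem \ref{th1}}

We begin by showing that $-Q^2$ is isolated among static states. Write a static state as
\[
V=-\nu\phi^2-\rho,\qquad\rho=\sum\nolimits'|U_j|^2,
\]
where $\sum'$ is the sum over the excited modes.

\begin{lem}\label{isol}
For every $K$ there is $\eta_2>0$ such that a static state with $\|V\|\le K$, $\sum\|U_j\|_{H^1}^2\le K^2$ and $\int\rho<\eta_2$ is equal to $-Q^2$.
\end{lem}

\begin{proof}
We first note that no $U_j$ has a positive eigenvalue $e$. Indeed, $f=\sqrt r\,U_j$ would solve $f''+(e-V+\frac1{4r^2})f=0$, and $\int_1^\infty|V|\,dr<\infty$ because $V\in L^1(\R^2)$. By Gronwall's inequality, $|f'|^2+e|f|^2$ would be bounded below on $(1,\infty)$ by a positive constant. This contradicts $U_j\in H^1$.

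Next, \eqref{GN} applied to $\sqrt\rho$ gives
\begin{equation}\label{rho}
\|\rho\|^2\le\frac2{M_Q}\Big(\int\rho\Big)\sum\nolimits'\|\nabla U_j\|^2 .
\end{equation}
Consider a sequence of static states with the stated bounds and with $\int\rho_k\to0$. Then $\|\rho_k\|\to0$. By Lemma \ref{radgap}, along a subsequence $V_k\to V=-\nu\phi^2$ in $L^2$ and $\nu_k\to\nu$, where $\omega(V)=1$ and $\phi$ is the ground state of $V$. So $\sqrt\nu\,\phi$ is a positive radial solution of the equation for $Q$, and hence equals $Q$.

For large $k$ we can therefore apply \eqref{coerc}, with $\nu=\nu_k$, to each excited mode of $V_k$. Summing over these modes and using \eqref{rho},
\[
0\ge c\sum\nolimits'\|\nabla U_j\|^2-2\|\rho_k\|^2\ge(c-o(1))\sum\nolimits'\|\nabla U_j\|^2 .
\]
So there are no excited modes, and $V_k=-Q^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $K$ be as in Proposition \ref{scale}, and put $\eta=\min(\eta_0,\eta_2)$.

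\medskip\noindent
{\bf Proof of (i).}
For small $\tau$, let $I_\tau=[T-\tau,T-\frac34\tau]$. Proposition \ref{univ} with $R=\tau/4$ gives
\[
\int_{I_\tau}D_{\tau/4}\,ds\le C/\tau .
\]
Here $C$ depends only on $M$, once $H_+\tau^2\le1$. Summing over a geometric sequence of $\tau$ proves \eqref{ext} and the upper bound in \eqref{vel}.

By Cauchy--Schwarz, $\int_{I_\tau}\|v\|\,ds\le C$. So by \eqref{omegadot}, $\log\omega$ varies by at most $C$ on each $I_\tau$. This proves \eqref{poly}.

If the upper limit in \eqref{vel} were zero, the variation of $\log\omega$ on $I_\tau$ would tend to zero with $\tau$. Then $\log\omega=o(|\log(T-t)|)$, which contradicts \eqref{lower}.

\medskip\noindent
{\bf Proof of (ii).}
Suppose that $\omega>0$ and $H\le\omega$ on $[t,T)$, as is the case for $t$ near $T$. By Lemmas \ref{radgap} and \ref{CT}, the bounds \eqref{wts} hold in the radial class with $h=0$ and $B=B(M)$. Proposition \ref{adiab} gives $|\dot m^\sharp|\le C$ and $|m^\sharp-m|\le C\lambda$. Also $\lambda\le C(T-t)$ by \eqref{omegadot}. Hence $m$ has a limit $m_*$, and
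\begin{equation}\label{mstar}
|m(t)-m_*|\le C(T-t).
\end{equation}
By Lemma \ref{radgap}, the functions $\tilde\phi(t)$ stay in a compact subset of $L^2$. So $\phi(t)$ concentrates at the origin, and $m_*\le\mu$.

\medskip\noindent
{\bf Proof of (iv).}
The lower bound in \eqref{typeI} always holds, by \eqref{lower}. If the upper bound fails, there are $t_k\to T$ with $\lambda_k=\lambda(t_k)=o(T-t_k)$. For $0\le s\le1$, put
\[
(u_k,n_k,v_k)(s,y)=(\lambda_ku,\lambda_k^2n,\lambda_k^2v)(t_k+\lambda_ks,\lambda_ky),\qquad L_k=-\Delta+n_k(s).
\]
Then
\begin{equation}\label{resc}
i\lambda_k\partial_su_k=L_ku_k,\qquad\partial_sn_k=-\nabla\cdot v_k,\qquad\partial_sv_k=-\nabla(n_k+|u_k|^2).
\end{equation}

\emph{Step 1. The potential becomes stationary.}
By \eqref{vel},
\[
\int_0^1\|v_k\|^2ds=\lambda_k\int_{t_k}^{t_k+\lambda_k}\|v\|^2dt\le\frac{C_*\lambda_k}{T-t_k}\longrightarrow0 .
\]
By \eqref{omegadot}, $\omega(n_k(s))\to1$ uniformly in $s$. So the rescaled solutions are bounded in $\mathcal X$ by $K+o(1)$.

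Pass to a subsequence such that $n_k(0)\rightharpoonup V$. The second equation of \eqref{resc} gives $\sup_s\|n_k(s)-n_k(0)\|_{H^{-1}}\to0$. Hence $n_k(s)\rightharpoonup V$ in $L^2$, uniformly in $s$. By Lemma \ref{radgap}, $\omega(V)=1$, and the ground states of $L_k$ converge in $H^1$, uniformly in $s$, to the ground state $\phi$ of $V$. By (ii),
\begin{equation}\label{pop}
|\langle u_k(s),\phi\rangle|^2\to m_*\quad\text{uniformly in }s .
\end{equation}
The third equation of \eqref{resc} shows that every weak limit of $n_k+|u_k|^2$ in $L^2((0,1)\times\R^2)$ is independent of $y$. Such a limit must be zero. Thus
\begin{equation}\label{dens}
\int_0^1|u_k|^2ds\rightharpoonup-V\quad\text{in }L^2,\qquad\text{and so}\quad\int|V|\le\mu .
\end{equation}

\emph{Step 2. The limit is a static state.}
On $L^2_{\rm rad}$, define
\[
\Gamma_kf=\int_0^1\langle f,u_k(s)\rangle\,u_k(s)\,ds,\qquad S=(1-\Delta)^{1/2}.
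\]
The operators $S\Gamma_kS$ are nonnegative, with trace at most $K^2+o(1)$. Along a subsequence they converge, when tested against compact operators, to a nonnegative operator $S\Gamma S$ of trace at most $K^2$. For radial $\chi\in C_c^\infty$, the operator $S^{-1}\chi S^{-1}$ is compact. So \eqref{dens} gives
\begin{equation}\label{tr}
\operatorname{tr}(\chi\Gamma)=-\int\chi V .
\end{equation}

For radial $f,g\in H^2$, the first equation of \eqref{resc} gives
\[
i\lambda_k\partial_s\big(\langle g,u_k\rangle\langle u_k,f\rangle\big)=\langle g,u_k\rangle\langle u_k,L_kf\rangle-\langle L_kg,u_k\rangle\langle u_k,f\rangle .
\]
The integral of the left side over $[0,1]$ is $O(\lambda_k)$. The products $u_k(s)\bar f$ and $u_k(s)\bar g$ lie in a compact subset of $L^2$. On the right side we may therefore replace $L_k$ by $L_V$, with an error that tends to zero uniformly in $s$. In the limit,
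\[
\langle\Gamma g,L_Vf\rangle=\langle\Gamma L_Vg,f\rangle .
\]
Thus $\Gamma$ commutes with the resolvent of $L_V$. The eigenspaces of $\Gamma$ for nonzero eigenvalues are finite dimensional, so they are spanned by eigenfunctions of $L_V$. We obtain
\[
\Gamma=\sum_j\langle\cdot,U_j\rangle U_j,\qquad\sum_j\|U_j\|_{H^1}^2\le K^2,
\]
with mutually orthogonal radial eigenfunctions $U_j$. By \eqref{tr}, $V=-\sum|U_j|^2$, so $V$ is a static state. By \eqref{pop}, its lowest mode has mass $\langle\Gamma\phi,\phi\rangle=m_*$.

\emph{Step 3. The alternative.}
Suppose that the excited modes have total mass less than $\eta$. By Lemma \ref{isol}, $V=-Q^2$, and so $m_*=M_Q$. Theorem \ref{th2} then forces $\mu\ge M_Q+\eta_0\ge M_Q+\eta$. This proves (iv).

\medskip\noindent
{\bf Proof of (iii).}
In the first case of (iv), \eqref{dens} gives $\mu\ge m_*+\eta$. In the second case this inequality is part of the conclusion. Hence \eqref{typeI} holds whenever $\mu<m_*+\eta$.
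\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $R\le1$ and $T>3R$, Proposition \ref{univ} with $t=R$ gives $|H|R^2\le C$. So for small $\eta_1$,
\[
T\le C|H|^{-1/2}\le C\sqrt{\eta_1}.
\]
Since $H<0$, \eqref{Mom} shows that $\omega>0$ on all of $[0,T)$. Thus \eqref{mstar} holds at $t=0$, and
\[
\mu-m_*\le\|u_0\|^2-m(0)+CT\le\eta_1+C\sqrt{\eta_1}.
\]
For small $\eta_1$ this is less than $\eta$, and Theorem \ref{th1}(iii) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} V. Bargmann, On the number of bound states in a central field of force, Proc. Nat. Acad. Sci. USA 38 (1952), 961--966.

\bibitem{BHHT} I. Bejenaru, S. Herr, J. Holmer, D. Tataru, On the 2D Zakharov system with $L^2$ Schr\"odinger data, Nonlinearity 22 (2009), 1063--1089.

\bibitem{BC} J. Bourgain, J. Colliander, On wellposedness of the Zakharov system, Int. Math. Res. Not. (1996), no. 11, 515--546.

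\bibitem{CT} J. M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973), 251--270.

\bibitem{FPZ} D. Fang, H. Pecher, S. Zhong, Low regularity global well-posedness for the two-dimensional Zakharov system, arXiv:0807.3400.

\bibitem{FZ} D. Fang, S. Zhong, $L^2$-concentration phenomenon for Zakharov system below energy norm, arXiv:math/0702181.

\bibitem{GLM} T.-E. Ghoul, J. Liu, N. Masmoudi, Asymptotic stability of self-similar blow-up for the two-dimensional Zakharov system, arXiv:2611.16731.

\bibitem{GTV} J. Ginibre, Y. Tsutsumi, G. Velo, On the Cauchy problem for the Zakharov system, J. Funct. Anal. 151 (1997), 384--436.

\bibitem{GM1} L. Glangetas, F. Merle, Existence of self-similar blow-up solutions for Zakharov equation in dimension two. I, Comm. Math. Phys. 160 (1994), 173--215.

\bibitem{GM2} L. Glangetas, F. Merle, Concentration properties of blow-up solutions and instability results for Zakharov equation in dimension two. II, Comm. Math. Phys. 160 (1994), 349--389.

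\bibitem{HK} T. Hmidi, S. Keraani, Blowup theory for the critical nonlinear Schr\"odinger equations revisited, Int. Math. Res. Not. (2005), no. 46, 2815--2828.

\bibitem{Ka} T. Kato, On the adiabatic theorem of quantum mechanics, J. Phys. Soc. Japan 5 (1950), 435--439.

\bibitem{Ke} J. B. Keller, Lower bounds and isoperimetric inequalities for eigenvalues of the Schr\"odinger equation, J. Math. Phys. 2 (1961), 262--266.

\bibitem{Ki} N. Kishimoto, Resonant decomposition and the $I$-method for the two-dimensional Zakharov system, Discrete Contin. Dyn. Syst. 33 (2013), 4095--4122.

\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{LPSSW} M. Landman, G. Papanicolaou, C. Sulem, P.-L. Sulem, X.-P. Wang, Stability of isotropic self-similar dynamics for scalar-wave collapse, Phys. Rev. A 46 (1992), 7869--7876.

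\bibitem{L} J. Liu, Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions, arXiv:2611.38976.

\bibitem{M1} F. Merle, Blow-up results of viriel type for Zakharov equations, Comm. Math. Phys. 175 (1996), 433--455.

\bibitem{M2} F. Merle, Lower bounds for the blowup rate of solutions of the Zakharov equation in dimension two, Comm. Pure Appl. Math. 49 (1996), 765--794.

\bibitem{MR} F. Merle, P. Rapha\"el, Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation, Comm. Math. Phys. 253 (2005), 675--704.

\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation, Duke Math. J. 163 (2014), 369--431.

\bibitem{MZ} F. Merle, H. Zaag, Determination of the blow-up rate for the semilinear wave equation, Amer. J. Math. 125 (2003), 1147--1164.

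\bibitem{W} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, Comm. Math. Phys. 87 (1983), 567--576.

\bibitem{Z} V. E. Zakharov, Collapse of Langmuir waves, Soviet Phys. JETP 35 (1972), 908--914.

\end{thebibliography}

\end{document}
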